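\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{rema*}{Remark}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\fa{\mathfrak a}\def\bK{\mathbf K}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\cO{\mathcal O}\def\cT{\mathcal T}\def\bs{\backslash}\def\sm{\setminus}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Split Kac-Moody groups over a number field:\\ cuspidal Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Eisenstein series of a split Kac-Moody group over a number field which are
induced from unramified cusp forms on a Levi subgroup of finite type. We continue them
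meromorphically, prove their functional equations and find the largest convex tube to which they
extend. They are entire exactly when the Levi subgroup is maximal among those of finite type;
this answers a question of L.~Carbone, K.-H.~Lee and D.~Liu. They are meromorphic on the whole
space exactly when the Weyl group of the Levi subgroup has a finite normalizer. The generalized
Cartan matrix is arbitrary.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Eisenstein series on Kac-Moody groups go back to Howard Garland, who dealt with loop groups. He
proved their convergence \cite{G06} and continued them as far as a certain wall, by means of
Maass-Selberg relations \cite{GMS}; D.~Liu extended the convergence to number fields \cite{Li}.
Then A.~Braverman and D.~Kazhdan over function fields \cite{BK}, and H.~Garland, S.~Miller and
M.~Patnaik over $\Q$ \cite{GMP}, found that the series induced from a cusp form on the underlying
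Chevalley group ignores this wall. It converges for every value of the parameter, so it is entire.

Less is known in indefinite type. Convergence is studied in \cite{CGLLM} and, for function fields,
in \cite{LLO}. L.~Carbone, K.-H.~Lee and D.~Liu found entire series in rank two \cite{CLL1}, and
asked in \cite{CLL2} for which parabolic subgroups the cuspidal Eisenstein series are entire. They
proved entirety, for almost all values of the group variable in a certain region, when the matrix
is symmetrizable and invertible and the parabolic subgroup is maximal and has a combinatorial
property called RD. This property already fails for the Levi subgroup of type $A_9$ in $E_{10}$
(\ref{6.2}).

We answer this question, as part of an extension of Langlands' theorem on cuspidal Eisenstein
series to all split Kac-Moody groups. Let $J$ be a set of simple roots of finite type and let
$\varphi\neq0$ be an unramified cusp form on the corresponding Levi subgroup. As in the works
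quoted, the Iwasawa component of the group variable is taken in the open Tits cone. We show that
the series induced from $\varphi$ is meromorphic on the tube over an explicit convex cone
$\Omega_J$, where it satisfies the expected functional equations (Theorem \ref{5.3}). It is entire
if and only if $J$ is maximal among the sets of finite type (Theorem \ref{5.5}); in particular this
holds for every maximal parabolic subgroup with finite dimensional Levi factor in an infinite
dimensional group. The cone $\Omega_J$ can be much larger than the trace of the Tits cone. It
cannot be enlarged, and it is the whole space if and only if the normalizer of $W_J$ in the Weyl
group is finite (Theorem \ref{5.6}).

To define the series we use results from G.~Rousseau's construction of the masure \cite{Ro}. He
computes in Mathieu's completion, whose unipotent subgroup receives integral coordinates from
twisted exponentials. This controls the fixator of a special point in any residual characteristic,
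without symmetrizability. In the first part we use this at all finite places at once, to project
the adelic group onto its Levi subgroups of finite type. All the analysis then takes place in
these reductive groups, and no Haar measure on the Kac-Moody group is needed.

The second part is a substitute for reduction theory. It shows that a rational chamber of large
height is very far from being dominant. The third part bounds the truncated Eisenstein series of
the Levi subgroups, uniformly for large parameters. Playing an estimate on Iwasawa components
against exponential decay is the mechanism of \cite{GMP}; we apply it to truncated series as well
as to cusp forms.

The fourth part introduces $\Omega_J$ and proves a version of Langlands' combinatorial lemma in
which only sets of finite type occur. In the fifth part we deduce a formula for the Kac-Moody
series in terms of truncated series of Levi subgroups, modelled on Arthur's inversion formula
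\cite[Lemma 1.5]{Ar80}. The three theorems follow. The appendix contains examples and a comparison
with earlier work.

\section{The adelic group and its Levi subgroups}\label{s1}

We fix the notation and define the series. The letters $C$ and $c$ stand for positive constants,
large and small, which may change from line to line.

\subsection{Root systems}\label{1.1}

1) Take any generalized Cartan matrix, indexed by a finite set $I$, and a root generating system
for it which is free, cofree and without cotorsion \cite[1.1]{Ro}. Let $T$ be its torus and $\fa$
the real span of the cocharacters, with any Euclidean norm. The simple roots $\alpha_i\in\fa^*$ are
linearly independent, and so are the coroots $\alpha_i^\vee\in\fa$. Choose $\varpi_i\in\fa^*$ and
$\varpi_i^\vee\in\fa$ with $\varpi_i(\alpha_j^\vee)=\alpha_j(\varpi_i^\vee)=\delta_{ij}$, and put
$\rho=\sum\varpi_i$, $\rho^\vee=\sum\varpi_i^\vee$.

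In $\fa$ we write $X\le Y$ if $Y-X\in\sum\R_{\ge0}\alpha_i^\vee$, and $X$ is \emph{dominant} if
all $\alpha_i(X)\ge0$. The same words are used dually in $\fa^*$, where we put
$|m|=m(\rho^\vee)$ for $m\ge0$. Let $W$ be the Weyl group, $\Phi^+$ the set of positive real roots
and $\Phi_w=\{\alpha\in\Phi^+\mid w\alpha<0\}$. A reduced word $w=s_{i_\ell}\cdots s_{i_1}$
numbers $\Phi_w$ as $\beta_1,\dots,\beta_\ell$, and
\begin{equation}\label{e1}
\lambda-w\lambda=\textstyle\sum_k\lambda(\beta_k^\vee)\alpha_{i_k}\qquad(\lambda\in\fa^*_\C).
\end{equation}
The interior of the Tits cone of $\fa$ is $\cT^\circ$. A dominant $X$ lies in it if and only if
$\{i\mid\alpha_i(X)=0\}$ is of finite type \cite[3.12]{Ka}.

\medskip
2) Let $S\subset I$ be connected and not of finite type. By \cite[4.3]{Ka} there is
$\theta_S=\sum_{i\in S}\theta_i\alpha_i$, with all $\theta_i>0$, such that the numbers
$\theta_S(\alpha_j^\vee)$, $j\in S$, are all zero ($S$ affine) or all negative ($S$ indefinite).
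They are $\le0$ for $j\notin S$. Hence $X\le Y$ implies $\theta_S(X)\ge\theta_S(Y)$.

A subset $S$ is \emph{tame} if its components are of finite or affine type. The span of its roots
then carries a positive semidefinite $W_S$-invariant form $(\ |\ )$, whose radical is spanned by
the $\theta$'s of the affine components. We have $(\mu|\alpha_i)=e_i\mu(\alpha_i^\vee)$ with
$e_i>0$, and we use this formula for all $\mu\in\fa^*$ and $i\in S$.

\medskip
3) \emph{The letters $J,K,Q$ always denote subsets of $I$ of finite type.} We have
$\fa=\fa_K\oplus\fa^K$, where $\fa_K=\bigcap_{k\in K}\ker\alpha_k$ and $\fa^K$ is spanned by the
$\alpha_k^\vee$, $k\in K$. Write $X=X_K+X^K$, and let $\fa_K^*$ be the annihilator of $\fa^K$. It
contains $\sigma_K=\sum_{i\notin K}\varpi_i$. Define linearly independent forms
$(\xi_i^K)_{i\in I}$ by
\[ X^K=\textstyle\sum_{k\in K}\xi_k^K(X)\alpha_k^\vee,\qquad
   \xi_i^K(X)=\alpha_i(X_K)\quad(i\notin K). \]
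The inverse of a Cartan matrix of finite type has nonnegative entries. So $X\le Y$ implies
$X_K\le Y_K$, and for $Y$ strictly dominant we have $Y_K\le Y$ and all $\xi_i^K(Y)>0$. With brackets
denoting characteristic functions, put, for $J\subset K$ and $D\subset I\sm J$,
\[ \tau_K=\prod_{i\notin K}[\xi_i^K>0],\qquad
\phi^K_{J,D}=\prod_{k\in K\cap D}\bigl(-[\xi_k^K>0]\bigr)\prod_{k\in K\sm(J\cup D)}[\xi_k^K\le0]. \]

\medskip
4) Let $W(J)$ be the set of $w\in W$ which send the $\alpha_j$, $j\in J$, to simple roots; these
form a set $wJ$. Put $D(w)=\{i\mid w^{-1}\alpha_i<0\}$, and let $w_J$ be the longest element of
$W_J$. The disjoint union $wJ\cup D(w)$ is the left descent set of $ww_J$, so it is of finite type.

If $K=J\cup\{i\}\ne J$ is of finite type, the element $w_Kw_J\in W(J)$ is called
\emph{elementary}. Every $w\in W(J)$ is a product $w_p\cdots w_1$, where $w_k$ is elementary for
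$w_{k-1}\cdots w_1J$ and the lengths add. The normalizer of $W_J$ is the semidirect product of
$W_J$ and $\{w\in W(J)\mid wJ=J\}$. See \cite{De}, \cite{BH} for both facts. So $W(J)$ is finite if
and only if this normalizer is finite.

Let $W(J,K)$ be the set of $w\in W(J)$ with $wJ\subset K$ which are minimal in $W_Kw$. Let
$w\in W(J)$ with $wJ\subset K$, and write $w=vw_1$ with $v\in W_K$ and $w_1$ minimal. Since
$w_1^{-1}$ keeps the positive roots of $K$ positive, the roots $w_1\alpha_j$, $j\in J$, are simple.
So $w_1\in W(J,K)$, and $D(w)\cap K=D(v)$.

\subsection{The groups (after Tits, Mathieu and Rousseau)}\label{1.2}

1) Let $G$ be the functor of Tits and $\widehat G$ that of Mathieu, with Borel subgroup
$\widehat B=T\ltimes\widehat U$. Over a field, $G$ is a subgroup of $\widehat G$, and both have
Tits systems with Weyl group $W$, the Borel subgroup of $G$ being $B=G\cap\widehat B$
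\cite[3.13, 3.16, 3.17]{Ro}. The parabolic subgroup $\widehat P_J$ is $M_J\ltimes\widehat U_J$,
with $M_J$ split reductive over $\Z$, and
$\widehat U=(\widehat U\cap M_J)\ltimes\widehat U_J$ over $\Z$ \cite[3.3, 3.10]{Ro}. We put
$P_J=G\cap\widehat P_J$ and write $Z_J$ for the connected centre of $M_J$.

\medskip
2) Let $F$ be a number field, with adeles $\A$. For a finite place $v$, let
$\bK_v\subset G(F_v)$ be the fixator of the origin of the masure. It contains the groups
$\bK_{J,v}=M_J(\cO_v)$. The essential fact that we take from \cite[4.11--4.14]{Ro} is
\begin{equation}\label{e2}
\bK_v\cap\widehat B(F_v)\subset T(\cO_v)\,\widehat U(\cO_v).
\end{equation}
For $v$ infinite, let $\bK_v\subset G(F_v)$ be the fixed group of the Chevalley involution
composed with complex conjugation. It contains the standard maximal compact subgroup $\bK_{J,v}$ of
$M_J(F_v)$. This involution exchanges $B$ and its opposite, so $\bK_v\cap\widehat B(F_v)$ is the
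maximal compact subgroup of $T(F_v)$.

\begin{prop}\label{1.3}
Every $x\in\widehat G(F_v)$ can be written $umk$ with $u\in\widehat U_J(F_v)$, $m\in M_J(F_v)$ and
$k\in\bK_v$. The class $\pi_J(x)=m\bK_{J,v}$ depends only on $x$.
\end{prop}

\begin{proof}
By the Iwasawa decomposition of $M_{\{i\}}$, we have $\widehat P_{\{i\}}\subset\widehat B\bK_v$.
So $\widehat B\bK_v$ is stable under left multiplication by the $\widehat P_{\{i\}}$, which
generate the group. This gives existence. For uniqueness, let $um\in\bK_v$ and write $m=bk'$ with
$b\in\widehat B\cap M_J$ and $k'\in\bK_{J,v}$. Then $ub\in\bK_v\cap\widehat B$. If $v$ is finite,
\eqref{e2} and the decomposition of $\widehat U$ over $\Z$ give $b\in M_J(\cO_v)$. If $v$ is
infinite, $b$ lies in the compact torus. In both cases $m\in\bK_{J,v}$.
\end{proof}

\subsection{The adelic group}\label{1.4}

Let $\widehat G_\A$ be the restricted product of the $\widehat G(F_v)$ with respect to the
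$\bK_v$. It contains $G(F)$ and the $M_J(\A)$. We have maps
$\pi_J:\widehat G_\A\to M_J(\A)/\bK_J$, where $\bK_J=\prod_v\bK_{J,v}$. They are equivariant for
$\widehat P_J$, and $\pi_J\circ\pi_K=\pi_J$ for $J\subset K$. Define $H:\widehat G_\A\to\fa$ by
$\chi(H(x))=\log|\chi(\pi_\emptyset(x))|_\A$ for the characters $\chi$ of $T$. By the product
formula, $H(x)_K$ is left invariant under $P_K(F)$. The distance of $\pi_K(x)$ into the cusps is
measured by
\[ r_K(x)=1+\inf\{\|H(\delta x)^K\|\mid\delta\in M_K(F)\}. \]
From now on the quotients $B\bs G$, $P_J\bs G$, $P_J\bs P_K$ and the Bruhat cells are taken over $F$.

\begin{lemm}\label{1.5}
For $x\in\widehat G_\A$ and $\gamma\in BwB$ we have $H(\gamma x)\le wH(x)$. For given $x$, $w$
and $N$, only finitely many $\gamma\in B\bs BwB$ satisfy $\rho(H(\gamma x))\ge-N$.
\end{lemm}

\begin{proof}
For $w=s_i$ we compute in $M_{\{i\}}$ through $\pi_{\{i\}}$. We find
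$H(\gamma x)=s_iH(x)-t\alpha_i^\vee$ with $t\ge0$. Here $t$ is a logarithmic height of $\gamma$ on
the projective line over $F$, so a bound on $t$ leaves finitely many $\gamma$. In general write
$\gamma=\gamma_1\cdots\gamma_\ell$ along a reduced word $s_{i_1}\cdots s_{i_\ell}$. Then
$wH(x)-H(\gamma x)=\sum t_k\,s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}^\vee$ with $t_k\ge0$, and these
coroots are positive. Both assertions follow.
\end{proof}

\subsection{Cusp forms and Eisenstein series}\label{1.6}

1) We consider cusp forms on $M_J(F)Z_J(F_\infty)\bs M_J(\A)/\bK_J$. Fix an arbitrary bound. Let
$\cA_J$ be spanned by those which are eigenfunctions of the invariant differential operators and
whose Laplace eigenvalue, for the Killing metric, is below this bound. It is a finite dimensional
space of bounded functions, with the sup norm. For $\varphi\in\cA_J$, $\lambda\in\fa^*_{J,\C}$ and
$J\subset K$ put
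\[ \varphi_\lambda(x)=\varphi(\pi_J(x))\,e^{(\lambda+\rho)(H(x)_J)},\qquad
E(\lambda,\varphi,g)=\sum_{\gamma\in P_J\bs G}\varphi_\lambda(\gamma g),\qquad
E^K(\lambda,\varphi,x)=\sum_{\delta\in P_J\bs P_K}\varphi_\lambda(\delta x). \]
The last series is the product of $e^{(\lambda+\rho)(H(x)_K)}$ and a classical cuspidal Eisenstein
series of $M_K$, evaluated at $\pi_K(x)$. This second factor is invariant under $Z_K(F_\infty)$ and
depends only on the restriction of $\lambda$ to $\fa^K$.

\medskip
2) For $w\in W(J)$, let $\bar w\in G(F)$ be the usual representative and $U_w$ the finite
dimensional unipotent group with roots $\Phi_{w^{-1}}$. Give $U_w(F)\bs U_w(\A)$ volume $1$ and
define $M(w,\lambda):\cA_J\to\cA_{wJ}$ by
\[ (M(w,\lambda)\varphi)_{w\lambda}(x)=\int_{U_w(\A)}\varphi_\lambda(\bar w^{-1}ux)\,du. \]
If $w\in W_K$, this is the classical intertwining operator of $M_K$. When the lengths add, Fubini's
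theorem gives $M(w_2w_1,\lambda)=M(w_2,w_1\lambda)M(w_1,\lambda)$. By \ref{1.1}.4, the integral
therefore converges when the $\re\lambda(\alpha_i^\vee)$, $i\notin J$, exceed a constant independent
of $w$, and it is a product of at most $\ell(w)$ elementary operators.

These belong to a finite list, and each is meromorphic in one variable $s=\lambda(\alpha_i^\vee)$.
Each is bounded in a half-plane $\re s\ge C$: its norm is at most
$\int e^{(\re\lambda+\rho)(H(\bar w^{-1}u)_J)}du$, which decreases with $\re s$ because
$H(\bar w^{-1}u)\le0$.

\section{Heights of rational chambers}\label{s2}

\emph{From now on $g\in\widehat G_\A$ satisfies $H(g)\in\cT^\circ$}, and the constants may depend
on $g$. We study the position of the points $H(\gamma g)$, $\gamma\in B\bs G$.

\subsection{The depth}\label{2.1}

Choose $\varepsilon>0$ such that $H(g)-\varepsilon\rho^\vee$ lies in the Tits cone, and let $H_1$ be
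its dominant conjugate. The point $H_+=H_1+\varepsilon\rho^\vee$ satisfies
$\alpha_i(H_+)\ge\varepsilon$ for all $i$. By \ref{1.5}, for $\gamma\in BwB$,
\begin{equation}\label{e3}
H(\gamma g)\le wH(g)\le H_+-\varepsilon(\rho^\vee-w\rho^\vee)\le H_+ .
\end{equation}
The \emph{depth} of a point $X\le H_+$ is $d(X)=\rho(H_+-X)\ge0$; we have $\|X\|\le C(1+d(X))$.
We put $d(\gamma)=d(H(\gamma g))$. By \eqref{e3} and \ref{1.5}, only finitely many
$\gamma\in B\bs G$ have bounded depth.

The next lemma is obvious when the matrix is symmetrizable.

\begin{lemm}\label{2.2}
For $w\in W$ write $\rho-w\rho=\sum m_i\alpha_i$ and
$\rho^\vee-w\rho^\vee=\sum m_i^\vee\alpha_i^\vee$. Then $m_i\le\exp(C\log^2(2+m_i^\vee))$.
\end{lemm}

\begin{proof}
a) Let $S$ be tame. The group $W_S$ preserves the span of the roots of $S$ and its radical. It acts
trivially on the radical and on $\fa^*$ modulo the span, and isometrically on the span modulo the
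radical. Its generators are thus block triangular, with three orthogonal diagonal blocks. So an
element of length $L$ has norm at most $C(1+L)^2$.

b) Let $u=s_{i_\ell}\cdots s_{i_1}$ be a reduced word for the minimal element of
$w^{-1}W_{I\sm\{i\}}$. Then $m_i=\rho(\varpi_i^\vee-u\varpi_i^\vee)$ and
$m_i^\vee=|\varpi_i-u\varpi_i|$. Put $x_k=\varpi_i-s_{i_k}\cdots s_{i_1}\varpi_i=\sum_jx_{k,j}\alpha_j$.
By minimality, $x_k-x_{k-1}$ is a positive integral multiple of $\alpha_{i_k}$. Hence
$\ell\le|x_\ell|=m_i^\vee$ and $x_k(\alpha_{i_k}^\vee)>0$.

Let $S$ be connected and indefinite, and let $p_k$ be the largest number with
$x_k\ge p_k\theta_S$. If $h>k$ and $j=i_h\in S$, then $x_{h,j}\ge1$ and
\[ 2x_{h,j}>\textstyle\sum_{l\ne j}|\alpha_l(\alpha_j^\vee)|\,x_{h,l}
\ge p_k\bigl(2\theta_j-\theta_S(\alpha_j^\vee)\bigr)\ge2(1+c)p_k\theta_j. \]
So a segment of the word which contains all letters of $S$ multiplies $p_k$ by at least $1+c$, and
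leaves it $\ge c$. As $p_\ell\le Cm_i^\vee$, there are at most $C\log(2+m_i^\vee)$ disjoint
segments of this kind.

c) Cut the word into consecutive segments, each as long as possible with a tame set of letters. A
segment together with the next letter contains all letters of some connected indefinite $S$. By b)
there are at most $C\log(2+m_i^\vee)$ segments. By a),
$\|u\|\le\exp(C\log^2(2+m_i^\vee))$, whence the result.
\end{proof}

\begin{prop}\label{2.3}
Let $\gamma\in G(F)$ and $R\ge2$. If $\alpha_i(H(\gamma g))\ge-R$ for all $i\in I$, then
$d(\gamma)\le\exp(C\log^2R)$.
\end{prop}

\begin{proof}
Let $\gamma\in BwB$ and $n=H_+-H(\gamma g)=\sum n_i\alpha_i^\vee$. Put $m=\rho-w\rho$, with the
notation of \ref{2.2}. By \eqref{e3}, $n_i\ge\varepsilon m_i^\vee$. Adding a constant to $R$, we may
assume that $R$ is large and that all $\alpha_i(n)\le R$. Lemma \ref{1.5} for $\gamma^{-1}$ gives
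$H(g)\le w^{-1}H(\gamma g)$, so $\rho(H(g))\le(\rho-m)(H_+-n)$. Since
$m(H_+)\ge\varepsilon|m|$, we get
\begin{equation}\label{e4}
d(\gamma)+\varepsilon|m|\le C+m(n).
\end{equation}
As $m(n)\le R|m|$, it is enough to bound $|m|$, and we may assume $m(n)\ge0$. Let
$S=\{i\mid m_i\ge|m|R^{-4}\}$, where $m\neq0$.

a) Suppose that $S$ has an indefinite component $S_0$. For $i\in S$ we have
$m_i\alpha_i(n)\ge-R|m|$, so $\alpha_i(n)\ge-R^5$. Hence
$-CR^5\le\theta_{S_0}(n)\le-c\sum_{i\in S_0}n_i$. For $i\in S_0$ we obtain $m_i^\vee\le CR^5$. By
\ref{2.2}, $|m|\le R^4m_i\le\exp(C\log^2R)$.

b) Suppose that $S$ is tame. Write $m=m_S+m'$ with $m_S=\sum_{i\in S}m_i\alpha_i$, and put
$\nu=\rho-m'$. For $i\in S$ we have $1\le\nu(\alpha_i^\vee)\le1+C|m|R^{-4}$. We argue as in
\cite[11.4]{Ka}. For $x$ in the span of the roots of $S$, the function
$\nu-x\mapsto(x|x)-2(\nu|x)$ is $W_S$-invariant. The $W_S$-orbit of $w\rho=\nu-m_S$ contains a point
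$\nu-y$, with $y\ge0$, which is positive on the coroots of $S$. There the function equals
$-(\nu-y|y)-(\nu|y)\le0$. Therefore
\[ (m_S|m_S)\le2(\nu|m_S)\le C|m|+C|m|^2R^{-4}. \]
On each affine component, remove from $m_S$ the largest possible multiple of its $\theta$. We get
$m_S=\theta+\bar m$, with $\theta\ge0$ in the radical and $\bar m\ge0$ supported on a set of finite
type. So $|\bar m|\le C|m|^{1/2}+C|m|R^{-2}$. Since $\theta(n)\le0$,
\[ m(n)\le R(|\bar m|+|m'|)\le CR|m|^{1/2}+C|m|R^{-1}. \]
For $R$ large, \eqref{e4} now gives $|m|\le CR^2$.
\end{proof}

\begin{coro}\label{2.4}
The sum of $e^{-3d(\gamma)}$ over $\gamma\in B\bs G$ is finite.
\end{coro}

\begin{proof}
An \emph{$i$-panel} is a fibre of $B\bs G\to P_{\{i\}}\bs G$. On it, $H(\gamma g)$ varies along a
line of direction $\alpha_i^\vee$. We use two classical facts about $M_{\{i\}}$: Minkowski's
theorem, and the bound of a convergent Eisenstein series by its leading term on a Siegel set. They
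say that each $i$-panel has an element $\gamma_0$ of minimal depth, that
$\alpha_i(H(\gamma_0g))\ge-C$, and that the sum of $e^{-\frac52(d(\gamma)-d(\gamma_0))}$ over the
panel is at most $C$. This constant depends only on $F$.

Take $R$ large. By \ref{2.3} and \ref{2.1}, for all $\gamma$ outside a finite set there is an $i$
with $\alpha_i(H(\gamma g))<-R$. Choose one, and call \emph{parent} of $\gamma$ an element
$\gamma_0$ of minimal depth in its $i$-panel. Then $d(\gamma)-d(\gamma_0)\ge(R-C)/2$, so every
chain of parents ends in the finite set. The sum of $e^{-3(d(\gamma)-d(\gamma_0))}$ over all
$\gamma$ with a given parent $\gamma_0$ is at most $C|I|e^{-(R-C)/4}\le1/2$. We conclude by a
geometric series.
\end{proof}

\begin{coro}\label{2.5}
For $\gamma\in P_K\bs G$ put $X=H(\gamma g)_K$ and $r=r_K(\gamma g)$.

a) We have $X\le H_+$, \ $r\le C(1+d(X))$ \ and \ $\sigma_K(H_+-X)\ge c\,d(X)-C$.

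b) At most $Ce^{3N}$ cosets $\gamma$ satisfy $d(X)\le N$.

c) If $\tau_K(X)=1$, then $X$ is dominant and $d(X)\le\exp(C\log^2(1+r))$.

d) If $K\cup\{i\}$ is not of finite type, then $\xi_i^K(X)>0$.
\end{coro}

\begin{proof}
By \ref{1.1}.3, $X\le(H_+)_K\le H_+$. The $\alpha_k(H_+-X)$, $k\in K$, are fixed, so the
coordinates of $H_+-X$ in $K$ are affine functions of the others. This gives the last inequality
of a). By reduction theory for $M_K$, the coset has a representative with
$\alpha_k(H(\gamma g))\ge-C$ for $k\in K$. The coordinates of $H(\gamma g)^K$ are then bounded
below, and $H(\gamma g)^K\le H_+-X$. This gives the bound on $r$, and also
$d(\gamma)\le d(X)+C$, so b) follows from \ref{2.4}. For c), apply \ref{2.3} to a representative
with $\|H(\gamma g)^K\|\le r$. For d), let $S$ be the component of $i$ in $K\cup\{i\}$; then
$\theta_i\alpha_i(X)=\theta_S(X)\ge\theta_S(H_+)>0$.
\end{proof}

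\section{Truncation in the Levi subgroups (after Arthur)}\label{s3}

This part concerns only the reductive group $M_K$. We fix $J\subset K$ and write $r=r_K$,
$\xi_k=\xi_k^K$. The variable $x\in M_K(\A)$ satisfies $H(x)_K=0$. A parameter is a form
$\mu=\sum_{k\in K\sm J}\mu_k\xi_k$, so that $\mu_k=\mu(\alpha_k^\vee)$.

\subsection{Recollections}\label{3.1} See \cite{La76}, \cite[II.1 and IV]{MW}, \cite{BL}.

1) (Godement) Let $Q\subset K$ and $N\ge0$. For $a$ large enough,
\[ \sum_{\delta\in P_Q\bs P_K}\exp\Bigl(Nr_Q(\delta x)+N\|H(\delta x)_Q\|
+a\sum_{k\in K\sm Q}\xi_k(H(\delta x))\Bigr)\le Ce^{Cr(x)}. \]

2) Let $f_Q$ denote the constant term of $f$ along $P_Q\cap M_K$. For $\psi\in\cA_J$, the constant
term $E^K(\mu,\psi)_Q$ is the sum of the $E^Q(v\mu,M(v,\mu)\psi)$ over $v\in W_K\cap W(J,Q)$.

3) (Langlands) The $E^K(\mu,\psi,x)$ and $M(v,\mu)$, $v\in W_K\cap W(J)$, are meromorphic in $\mu$,
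and $E^K(\mu,\psi,x)=E^K(v\mu,M(v,\mu)\psi,x)$. For $\mu$ imaginary, $M(v,\mu)$ is regular, and
unitary for the Petersson products. For every ball there is a polynomial $q$, a product of
nonconstant functions $\mu(\alpha^\vee)-s$ with $\alpha$ a root of $M_K$, such that on this ball
$q(\mu)E^K(\mu,\psi,x)$ is holomorphic and bounded by $C\|\psi\|e^{Cr(x)}$.

\subsection{The truncation operator}\label{3.2}

For a function $f$ which is left invariant under $M_K(F)$, put
\[ \Lambda^Kf(x)=\sum_{Q\subset K}(-1)^{|K\sm Q|}\sum_{\delta\in P_Q\bs P_K}
f_Q(\delta x)\prod_{k\in K\sm Q}[\xi_k(H(\delta x))>0]. \]
This is Arthur's operator \cite{Ar80}, with truncation parameter $0$ instead of a large one. The
sums are finite, and $\Lambda^Kf=f$ if $f$ is cuspidal. It commutes with multiplication by
functions of $H(x)_K$, and we apply it on $\widehat G_\A$ through $\pi_K$.

The next lemma combines the proof of \cite[Lemma 1.4]{Ar80} with analyticity. For cusp forms,
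exponential decay is due to J.~Bernstein; see \cite{KO} and \cite[Appendix]{GMP}.

\begin{lemm}\label{3.3}
Let $f$ be continuous on $M_K(F)Z_K(F_\infty)\bs M_K(\A)/\bK_K$, with $|f|\le e^{Nr}$ and $N\ge1$.
Then $|\Lambda^Kf|\le e^{CNr}$. If moreover $f$ is a Laplace eigenfunction, with eigenvalue of
modulus at most $N^2$, then $|\Lambda^Kf|\le\exp(CNr-e^{cr})$. The constants depend only on $M_K$
and $F$.
\end{lemm}

\begin{proof}
a) Fix a sufficiently regular $Y\in\fa^K$. By \cite[Lemma 6.4]{Ar78} there are characteristic
functions $F^S$ of compact subsets of the quotients $M_S(F)\bs M_S(\A)^1$, pulled back to $M_K(\A)$,
such that for $Q\subset K$
\[ \sum_{S\subset Q}\ \sum_{\delta\in P_S\bs P_Q}F^S(\delta x)
\prod_{k\in Q\sm S}[\xi_k^S(H(\delta x)-Y)>0]=1. \]
Inserting this, we get
\[ \Lambda^Kf(x)=\sum_{S\subset K}\ \sum_{\delta\in P_S\bs P_K}F^S(\delta x)
\sum_{S'\subset Q\subset S''}(-1)^{|K\sm Q|}f_Q(\delta x), \]
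where, with $X=H(\delta x)$, we put $S'=S\cup\{k\mid\xi_k(X)\le0\}$ and
$S''=S\cup\{k\mid\xi_k^S(X-Y)>0\}$, both inside $K$.

Consider a term with $F^S(\delta x)=1$ and $S'\subset S''$, and choose $\delta$ in its coset so
that $X^S$ is bounded. Then $\alpha_k(X)\ge-C$ for $k\in S''$, and $\alpha_k(X)\le C$ for
$k\in S$ or $k\notin S''$. Let $t$ be the maximum of $1$ and the $\alpha_k(X)$, $k\in S''\sm S'$.
Write $X=X^+-X^-$, separating the positive and negative coordinates $\xi_k(X)$. On the support of
$X^-$ we have $\alpha_k(X)\ge-C$, and on that of $X^+$ we have $\alpha_k(X)\le Ct$. For an
invariant scalar product, $(X^+|X^-)\le0$. So
\[ (X^-|X^-)\le-(X|X^-)\le C\|X^-\|,\qquad (X^+|X^+)\le(X|X^+)\le Ct\|X^+\|. \]
Thus $\|X^-\|\le C$ and $r(x)\le1+\|X\|\le Ct$. By \ref{1.5}, $\rho(X)\le Cr(x)$, and therefore
$\|X\|\le Cr(x)$. By \ref{3.1}.1 for $Q=\emptyset$ there are at most $Ce^{Cr(x)}$ such terms. The
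constant terms involve only points $y'$ with $H(y')=X$, for which $r(y')\le Cr(x)$. This proves
the first bound.

b) Suppose $\Delta f=-\kappa f$ with $|\kappa|\le N^2$. Then $f(z)e^{u\sqrt\kappa}$ is harmonic on
the product of the symmetric space and $\R$. Apply the interior analytic estimates for elliptic
equations \cite{MN} on a ball of radius $1$; by homogeneity their constants do not depend on its
centre. For $V$ in the Lie algebra of $M_K(F_\infty)$, for $p\ge1$ and for $y'$ as above, we get
\[ |V^pf(y')|\le(Cp\|V\|)^pe^{CNr(x)}. \]

c) For bounded $r(x)$ the second bound follows from the first. So assume $t=\alpha_k(X)$ large,
with $k\in S''\sm S'$. We pair each $Q\ni k$ with $Q\sm\{k\}$, and estimate $f_Q-f_{Q\sm\{k\}}$ at
$\delta x$. We may replace $\delta x$ by $y=\omega b$, where $\omega$ lies in a fixed compact subset
of the adelic Borel subgroup of $M_Q$, and $b$ is a positive real element of $T$, embedded
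diagonally in $T(F_\infty)$, with $H(b)=X$.

The positive roots $\beta$ of $M_Q$ which involve $\alpha_k$ satisfy $\beta(X)\ge t-C$. So
$\mathrm{Ad}(y^{-1})$ multiplies lengths on the sum of their root spaces by at most
$Ce^{-t/[F:\Q]}$. We pass from $f_Q$ to $f_{Q\sm\{k\}}$ by averaging over their root groups, in
order of decreasing height. Each average is over $F\bs\A$. As the finite part of $y$ stays in a
compact set, it is an average over a fixed real torus, which we perform circle by circle. A
function on $\R/\Z$ differs from its mean by at most the sup of its $p$-th derivative. By b),
\[ |f_Q(y)-f_{Q\sm\{k\}}(y)|\le(Cpe^{-t/[F:\Q]})^pe^{CNr(x)}. \]
Take for $p$ the integer part of $e^{t/[F:\Q]}/(eC)$. Since $t\ge c\,r(x)$, the second bound follows.
\end{proof}

\begin{lemm}\label{3.4}
There is $a$ such that, if all $\re\mu_k\ge a$,
\[ \Lambda^KE^K(\mu,\psi,x)=\sum_{v\in W_K\cap W(J)}\ \sum_{\delta\in P_{vJ}\bs P_K}
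\phi^K_{vJ,D(v)}(H(\delta x))\,(M(v,\mu)\psi)_{v\mu}(\delta x). \]
The sum of the moduli of the terms is at most $C\|\psi\|e^{Cr(x)}$, with $C$ independent of $\mu$.
\end{lemm}

\begin{proof}
The formula is that of Langlands and Arthur \cite[Lemma 4.1]{Ar80}. Insert \ref{3.1}.2 in
\ref{3.2} and expand the series $E^Q$. The coefficient of the term $(v,\delta)$ is the sum of
$\prod_{k\in K\sm Q}(-[\xi_k>0])$ over $vJ\subset Q\subset K\sm D(v)$, which is $\phi^K_{vJ,D(v)}$.

For $k\in K\sm vJ$, the number $\re\mu(v^{-1}\alpha_k^\vee)$ is $\le-a$ if $k\in D(v)$, and $\ge a$
otherwise. So on the support of $\phi^K_{vJ,D(v)}$ we have
$\re v\mu\le-a\sum|\xi_k|\le a\sum\xi_k$, with $k$ running over $K\sm vJ$. The operators $M(v,\mu)$
are bounded (\ref{1.6}.2), and \ref{3.1}.1 gives the estimate.
\end{proof}

\begin{prop}\label{3.5}
Let $J\subset Q\subset K$. Write $\mu=\mu'+\mu''$, where $\mu'$ has its coordinates in $Q\sm J$ and
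$\mu''$ in $K\sm Q$. Let $\cB$ be a ball in the space of the $\mu'$, and let $q(\mu')$ be given by
\ref{3.1}.3 for $M_Q$. There is $a$ with the following property. For $\mu'\in\cB$ and
$\re\mu_k\ge a$, $k\in K\sm Q$, the function $q(\mu')\Lambda^KE^K(\mu,\psi,x)$ is holomorphic, and
its modulus is at most
\[ C\|\psi\|\min\Bigl(e^{Cr(x)},\ \exp\bigl(C(1+\|\mu\|)r(x)-e^{cr(x)}\bigr)\Bigr). \]
\end{prop}

\begin{rema*}
What matters is that the first bound does not grow with $\mu''$. This is why we truncate at $0$.
\end{rema*}

\begin{proof}
We may fix $\psi$, an eigenfunction of the invariant differential operators.

a) We have $E^K(\mu,\psi,x)=\sum_{\delta\in P_Q\bs P_K}e^{\mu''(H(\delta x))}E^Q(\mu',\psi,\delta x)$.
By \ref{3.1}.3 and \ref{3.1}.1, there is $a_0$ such that $q(\mu')$ times this series converges
absolutely, with sum at most $Ce^{Cr(x)}$, when $\mu'\in\cB$ and all coordinates of $\re\mu''$ equal
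$a_0$. If $\nu$ has nonnegative coordinates, then $\nu(H(\delta x))\le C\|\nu\|r(x)$ by \ref{1.5}.
So, when the coordinates of $\re\mu''$ are $\ge a_0$, the function $q(\mu')E^K(\mu,\psi,x)$ is
holomorphic and bounded by $e^{Nr(x)}$, with $N=C_\cB+C\|\re\mu''\|$. Its Laplace eigenvalue is
$O(1+\|\mu\|^2)$. Lemma \ref{3.3} gives the second bound of the statement, and also
\begin{equation}\label{e5}
|q(\mu')\Lambda^KE^K(\mu,\psi,x)|\le\exp\bigl((C_\cB+C_0\|\re\mu''\|)\,r(x)\bigr),
\end{equation}
where $C_0$ does not depend on $\cB$.

b) We fix $x$ and show, by a standard argument of several complex variables, that the exponential
type in $\mu''$ is zero. Let $\cB_n$ be the ball of radius $n$ about a point whose coordinates are
large and real, and take $n_0\ge2$ with $\cB\subset\cB_{n_0}$. For an integer $n>n_0$, let $q_n$ be
the polynomial attached to $\cB_n$, and suppose the coordinates of $\re\mu''$ large in terms of
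$n$. Then $q_n\Lambda^KE^K$ satisfies \eqref{e5} on $\cB_n$, and by \ref{3.4} it is bounded on
$\cB_1$ independently of $\mu''$. Hadamard's three circles theorem gives, on $\cB_{n_0}$,
\[ |q_n(\mu')\Lambda^KE^K(\mu,\psi,x)|\le
C_{n,x}\exp\Bigl(C_0\,r(x)\,\|\re\mu''\|\,\frac{\log n_0}{\log n}\Bigr). \]

c) Put $a=a_0+1$. Take $\mu'\in\cB$ where no $q_n$ vanishes. Write the given $\mu''$ as
$\mu''_0+\nu$, where the coordinates of $\re\mu''_0$ equal $a_0$ and those of $\nu$ are real and
$\ge1$. For $u\ge0$, let $m(u)$ be the sup of
$|q(\mu')\Lambda^KE^K(\mu'+\mu''_0+z\nu,\psi,x)|$ on the line $\re z=u$. By \eqref{e5} and the three
lines theorem, $\log m$ is convex. By b), $\limsup u^{-1}\log m(u)\le0$. So $m$ does not increase,
and $m(1)\le m(0)\le e^{Cr(x)}$ by \eqref{e5}. The points $\mu'$ used are dense in $\cB$, and the
first bound follows by continuity.
\end{proof}

\section{The cone $\Omega_J$ and the combinatorial lemma}\label{s4}

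We return to the Kac-Moody root system and prepare the summation over $W(J)$.

\subsection{The cone}\label{4.1}

1) Let $\Sigma_J$ be the union of the sets $\Phi_w$, $w\in W(J)$. We define
\[ \Omega_J=\Bigl\{\sigma\in\fa_J^*\ \Big|\
\liminf_{\alpha\in\Sigma_J}\ \sigma(\alpha^\vee)/\rho(\alpha^\vee)>0\Bigr\}, \]
the lower limit being $+\infty$ if $\Sigma_J$ is finite. Otherwise it is a concave Lipschitz
function of $\sigma$. So $\Omega_J$ is an open convex cone, equal to $\fa_J^*$ if and only if
$W(J)$ is finite. For $\sigma$ in a compact subset of $\Omega_J$,
\begin{equation}\label{e6}
\sigma(\alpha^\vee)\ge c\,\rho(\alpha^\vee)\quad\text{for all $\alpha\in\Sigma_J$ outside a fixed finite set.}
\end{equation}
If $\sigma\in\fa_J^*$ lies in the open Tits cone of $\fa^*$, so does $\sigma-c\rho$, and the
inequality \eqref{e6} holds for almost all positive roots. Hence $\sigma_K\in\Omega_J$ for
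$K\supset J$.

For $w\in W(J)$, the sets $w\Sigma_J$ and $\Sigma_{wJ}$ differ by finitely many roots, so
$w\Omega_J=\Omega_{wJ}$. If $w\in W(J,K)$ and $\beta$ is a positive root of $M_K$ but not of
$M_{wJ}$, then $w^{-1}\beta\in\Sigma_J$: this root is positive and is made negative by
$w_Kw_{wJ}w\in W(J)$.

\medskip
2) Put $h(w)=1+\sum_{\alpha\in\Phi_w}\rho(\alpha^\vee)$. By \eqref{e1},
$\|w\lambda\|\le Ch(w)\|\lambda\|$. Only finitely many coroots have bounded height, so
$\ell(w)=o(h(w))$. The sum of the coroots of $\Phi_w$ determines $w$, so the number of $w$ with
$h(w)\le N$ is bounded by a polynomial in $N$. Therefore, as in \cite[\S3]{CGLLM},
\begin{equation}\label{e7}
\textstyle\sum_{w\in W}C^{\ell(w)}e^{-c\,h(w)}<\infty\qquad\text{for all }C,c>0.
\end{equation}

\begin{lemm}\label{4.2}
Let $\cB$ be a compact subset of the tube $\Omega_J+i\fa_J^*$, and let $\lambda\in\cB$.

a) There is a product $q$ of functions $\lambda(\alpha^\vee)-s$, $\alpha\in\Sigma_J$, such that for
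all $w\in W(J)$ the operator $q(\lambda)M(w,\lambda)$ is holomorphic on $\cB$, of norm at most
$C^{\ell(w)+1}$.

b) Let $w\in W(J,K)$, and let $X\in\fa_K$ be dominant with $X\le H_+$. Then
$\re(w\lambda)(X)\le C(1+d(X))-c\,h(w)$.
\end{lemm}

\begin{proof}
a) The elementary factors of $M(w,\lambda)$ are evaluated at numbers $\lambda(\alpha^\vee)$, for
distinct $\alpha\in\Phi_w$. By \eqref{e6} and \ref{1.6}.2 they are holomorphic and bounded, except
when $\alpha$ lies in a fixed finite set. This leaves finitely many meromorphic functions, whose
poles on $\cB$ are removed by $q$.

b) Put $\sigma=\re\lambda$ and $\sigma-w\sigma=\sum m_i\alpha_i$. By \eqref{e1} and \eqref{e6},
all $m_i\ge-C$ and $\sum m_i\ge c\,h(w)-C$. The set $K'=\{i\mid\alpha_i(X)<\varepsilon\}$ contains
$K$. It is of finite type, because
$\theta_S(X)\ge\theta_S(H_+)\ge\varepsilon|\theta_S|$ for every connected $S$ which is not. Put
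$N=\sum_{i\notin K'}|m_i|$.

Let $w'\in W(J,K')$ be the minimal element of $W_{K'}w$, and $m'=\sigma-w'\sigma$. The coordinates
of $m'$ are $\ge-C$, and outside $K'$ they are the $m_i$. For $k\in K'$, the root
$w'^{-1}\alpha_k$ lies in $\Sigma_J$ or is a simple root of $J$; so $m'(\alpha_k^\vee)\le C$. As the
inverse Cartan matrix of $K'$ is nonnegative, we get $\|m'\|\le C(1+N)$. The group $W_{K'}$ is
finite, so $\|w\sigma\|\le C(1+N)$, and hence $h(w)\le C(1+N)$. Finally
\[ (w\sigma)(X)=\sigma(X)-\textstyle\sum m_i\alpha_i(X)\le C(1+\|X\|)-\varepsilon N.\qedhere \]
\end{proof}

\begin{lemm}\label{4.3}
Let $D\subset I\sm J$ be such that $J\cup D$ is of finite type, and let $X\le Y$ with $Y$ strictly
dominant. The sum of $\tau_K(X)\phi^K_{J,D}(X)$ over the sets $K\supset J$ of finite type is $1$ if
$D=\emptyset$, and $0$ otherwise.
\end{lemm}

\begin{proof}
The points $X$ in question form an open convex set $\mathcal X$. If $K\cup\{i\}$ is not of finite
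type, then $\xi_i^K>0$ on $\mathcal X$, by the proof of \ref{2.5}.d. Replacing $X$ by
$X-t\rho^\vee$, with $t>0$ small, changes no term. So we may assume that $X$ lies on none of the
hyperplanes $\ker\xi_i^K$, where $K\supset J$ and $i\notin J$.

Let us cross one of these hyperplanes at a point $X_0\in\mathcal X$ which lies on no other. The
term $K$ can change only if $\xi_i^K(X_0)=0$ for some $i\notin J$, and this $i$ is unique. Then
$K_1=K\sm\{i\}$ and $K_2=K\cup\{i\}$ are both of finite type. The forms $\xi_i^{K_1}$ and
$\xi_i^{K_2}$ vanish exactly where the two projections $X_{K_1}$ and $X_{K_2}$ agree. They are
positive on $\rho^\vee$, hence positively proportional. Moreover
$\xi_l^{K_1}(X_0)=\xi_l^{K_2}(X_0)\ne0$ for $l\notin J\cup\{i\}$. Near $X_0$, the sum of the terms
$K_1$ and $K_2$ is therefore a constant multiple of $[\xi_i>0]+[\xi_i\le0]$ if $i\notin D$, and of
$[\xi_i>0]-[\xi_i>0]$ if $i\in D$. It does not change.

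So the total is constant on $\mathcal X$. At $X=\rho^\vee$ all the forms are positive, and it
equals $\sum_{J\subset K\subset J\cup D}(-1)^{|K\sm J|}$.
\end{proof}

\section{The cuspidal Eisenstein series}\label{s5}

We now put the preceding parts together. Recall that $J$ is of finite type, that $\varphi\in\cA_J$
and that $H(g)\in\cT^\circ$.

\begin{prop}\label{5.1}
a) The series $E(\lambda,\varphi,g)$ converges absolutely and locally uniformly when the
$\re\lambda(\alpha_i^\vee)$, $i\notin J$, are large enough.

b) Let $K\supset J$, let $\cB$ be a ball in $\fa^*_{J,\C}$ and let $q$ be as in \ref{3.1}.3. For $t$
large, the series $\sum_{\gamma\in P_K\bs G}q(\lambda)E^K(\lambda+t\sigma_K,\varphi,\gamma g)$
converges absolutely and uniformly for $\lambda\in\cB$.
\end{prop}

\begin{proof}
By \ref{3.1}.3 and \ref{2.5}.a, the term $\gamma$ in b) is at most $C_te^{(C-ct)d(X)}$, where
$X=H(\gamma g)_K$. We conclude by \ref{2.5}.b. The same estimate with $K=J$ gives a).
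\end{proof}

\begin{prop}\label{5.2}
When the $\re\lambda(\alpha_i^\vee)$, $i\notin J$, are large enough,
\begin{equation}\label{e8}
E(\lambda,\varphi,g)=\sum_{K}\ \sum_{w\in W(J,K)}\ \sum_{\gamma\in P_K\bs G}
\tau_K(H(\gamma g))\ \Lambda^KE^K\bigl(w\lambda,M(w,\lambda)\varphi,\gamma g\bigr),
\end{equation}
where $K$ runs over the subsets of finite type.
\end{prop}

\begin{proof}
Apply \ref{4.3} to $wJ$, $D(w)$ and $H(\gamma g)\le H_+$. Since $D(w)$ is empty only for $w=1$,
\[ E(\lambda,\varphi,g)=\sum_{w\in W(J)}\ \sum_{\gamma\in P_{wJ}\bs G}\ \sum_{K\supset wJ}
(\tau_K\phi^K_{wJ,D(w)})(H(\gamma g))\,(M(w,\lambda)\varphi)_{w\lambda}(\gamma g). \]
For given $K$, write $w=vw_1$ as in \ref{1.1}.4, and $\gamma=\delta\gamma_1$ with
$\gamma_1\in P_K\bs G$. By \ref{3.4}, the sum over $(v,\delta)$ is the term $(K,w_1,\gamma_1)$ of
\eqref{e8}.

It remains to justify the rearrangement. Let $\sigma=\re\lambda$, with
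$\sigma(\alpha_i^\vee)\ge a$ for $i\notin J$. Let $X=H(\gamma_1g)_K$ satisfy $\tau_K(X)=1$. By
\ref{3.4}, \ref{1.6}.2 and \ref{2.5}.a, the sum of the moduli over $(v,\delta)$ is at most
$C^{\ell(w_1)+1}\exp(Cd(X)+(w_1\sigma)(X))$. Both $X$ and $\sigma-\sigma_J$ are dominant. By
\ref{2.5}.a, and \ref{4.2}.b at the point $\sigma_J$,
\[ (w_1\sigma)(X)\le(\sigma-\sigma_J)(X)+(w_1\sigma_J)(X)\le C_\sigma+(C-ca)d(X)-c\,h(w_1), \]
where $C$ and $c$ do not depend on $a$. For $a$ large the sum is finite, by \ref{2.5}.b and
\eqref{e7}.
\end{proof}

\begin{theo}\label{5.3}
Let $J$ be of finite type, $\varphi\in\cA_J$ and $g\in\widehat G_\A$ with $H(g)\in\cT^\circ$. Then
$E(\lambda,\varphi,g)$ extends meromorphically to the tube $\Omega_J+i\fa_J^*$. Its poles lie on a
locally finite family of hyperplanes $\lambda(\alpha^\vee)=s$ with $\alpha\in\Sigma_J$. For every
$w\in W(J)$,
\[ E(\lambda,\varphi,g)=E\bigl(w\lambda,M(w,\lambda)\varphi,g\bigr). \]
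\end{theo}

\begin{proof}
Let $\cB$ be a compact subset of the tube. We show that the right side of \eqref{e8}, multiplied by
a product $q$ of functions $\lambda(\alpha^\vee)-s$ with $\alpha\in\Sigma_J$, is a normally
convergent series of holomorphic functions on $\cB$. The tube is convex and contains the domain of
\ref{5.2}, so this will prove the first two assertions.

a) Let $w\in W(J,K)$ and $k\in K\sm wJ$. The root $\beta_k=w^{-1}\alpha_k$ lies in $\Sigma_J$, and
the coordinate $\mu_k$ of $\mu=w\lambda$ is $\lambda(\beta_k^\vee)$. So on $\cB$
\[ |\mu_k|\le C\rho(\beta_k^\vee),\qquad\re\mu_k\ge c\,\rho(\beta_k^\vee)-C. \]
Define $1=b_0<b_1<\dots<b_{|I|+1}$ as follows. Given $b_p$, apply \ref{3.5}, for all triples of
subsets, to balls containing all $\mu'$ with coordinates of modulus $\le Cb_p$. Then choose
$b_{p+1}$ so that $cb_{p+1}-C$ exceeds the numbers $a$ obtained.

For given $K$ and $w$, some interval $(b_p,b_{p+1}]$ contains none of the $\rho(\beta_k^\vee)$. So
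\ref{3.5} applies on all of $\cB$, with $Q=wJ\cup\{k\mid\rho(\beta_k^\vee)\le b_p\}$. As functions of
$\lambda$, the polynomials $q(\mu')$ which occur belong to a finite list, and they have the
required form by \ref{4.1}.1. Let $q$ be the product of these and of the polynomial of \ref{4.2}.a.

b) Consider a term with $\tau_K=1$, and put $X=H(\gamma g)_K$, $r=r_K(\gamma g)$, $h=h(w)$. By
\ref{3.5} and \ref{4.2}, its product with $q$ is holomorphic and bounded on $\cB$ by
\[ C^{\ell(w)+1}\,e^{-ch}\,e^{Cd(X)+Cr}\min\bigl(1,\exp(Chr-e^{cr})\bigr). \]
Put $L(n)=\exp(C\log^2(2+n))$, so that $L(n)=e^{o(n)}$. By \ref{2.5}.b and \ref{2.5}.c, the sum of
$e^{Cd(X)+Cr}$ over the $\gamma$ with $\tau_K=1$ and $n\le r<n+1$ is at most $e^{L(n)}$. So the sum
over $\gamma$ is bounded by
\[ C^{\ell(w)+1}\,e^{-ch}\sum_{n\ge1}e^{L(n)}\min\bigl(1,\exp(Chn-e^{cn})\bigr). \]
Take $C_1$ large. For $n>C_1\log(2h)$ we have $L(n)+Chn\le\frac12e^{cn}$, and these $n$ contribute
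a bounded amount. The others contribute $e^{o(h)}$, because $L(C_1\log(2h))=h^{o(1)}$. The sum over
$w$ now converges by \eqref{e7}.

c) Let $K\supset J$, and take in \ref{5.1}.b a large ball about $0$. For $t$ large, its translate by
$t\sigma_K$ lies in the tube and meets the domain of \ref{5.1}.a. By analytic continuation we have
on this translate
\begin{equation}\label{e9}
E(\lambda,\varphi,g)=\textstyle\sum_{\gamma\in P_K\bs G}E^K(\lambda,\varphi,\gamma g).
\end{equation}
If $w\in W_K$ is elementary, it fixes $\sigma_K$. So its functional equation follows from
\eqref{e9}, for $J$ and for $wJ$, and from \ref{3.1}.3. The general case follows by composition.
\end{proof}

\begin{prop}\label{5.4}
Suppose that $K=J\cup\{i\}\ne J$ is of finite type and that $\varphi\ne0$. There are $s_0\neq0$ and
$g$, with $H(g)\in\cT^\circ$, such that $E(\lambda,\varphi,g)$ has a pole along the hyperplane
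$\lambda(\alpha_i^\vee)=s_0$.
\end{prop}

\begin{proof}
a) Put $w=w_Kw_J$ and $s=\lambda(\alpha_i^\vee)$. We first show that $M(w,\lambda)\varphi$ has a
pole. Write $\varphi$ as a sum of linearly independent eigenforms $\psi$ of the Hecke operators and
invariant differential operators. For each of them $M(w,\lambda)\psi=b(s)\,{}^w\psi$, where
${}^w\psi$ is the transport of $\psi$ by $\bar w$ \cite{La71}. So it suffices to see that $b$ is
not entire.

We recall its properties. For $\re s$ large, $b$ is the product of an absolutely convergent Euler
product and of at least one quotient $\Gamma_v(js+z)/\Gamma_v(js+z+1)$, with $v$ infinite and
$j\ge1$ \cite{La71}. So it tends to $0$ along vertical lines there. It is bounded in a right
half-plane (\ref{1.6}.2). By the Maass-Selberg relation it is bounded in every region
$0\le\re s\le C$, $|\mathrm{Im}\,s|\ge1$ \cite[IV.3]{MW}. By unitarity,
$b(s)\overline{b(-\bar s)}=1$.

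If $b$ were entire, it would have no zero. Then $\log|b|$ would be harmonic, bounded above for
$\re s\ge0$ and zero on the imaginary axis. By the Herglotz representation it would be a constant
multiple of $\re s$. This contradicts the decay on vertical lines.

b) Let $s_0$ be a pole of $M(w,\lambda)\varphi$; it is not $0$. By \ref{3.1}.2 it is a pole of the
family $E^K(\lambda,\varphi,\cdot)$, of order $p\ge1$ say. Fix $\lambda_0$ with
$\lambda_0(\alpha_i^\vee)=s_0$, and let $f(x)$ be the value of $(s-s_0)^pE^K(\lambda,\varphi,x)$ at
$\lambda_0$. By \eqref{e9}, for $t$ large, $(s-s_0)^pE(\lambda,\varphi,g)$ is holomorphic at
$\lambda_0+t\sigma_K$, with value
\[ \textstyle\sum_{\gamma\in P_K\bs G}e^{t\sigma_K(H(\gamma g))}f(\gamma g). \]
Choose $g\in M_K(\A)$ with $f(g)\ne0$. After multiplying it by an element of $Z_K(F_\infty)$, we
may assume that $H(g)$ is $W_K$-conjugate to a dominant point $Y$ with $\alpha_l(Y)\ge1$ for
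$l\notin K$. Then $H(g)\in\cT^\circ$. For $u\notin W_K$ we have $\sigma_K(uY)\le\sigma_K(Y)-1$, by
\eqref{e1} applied to $u^{-1}$ and its first letter outside $K$. By \ref{1.5}, it follows that
$\sigma_K(H(\gamma g))\le\sigma_K(H(g))-1$ for $\gamma\notin P_K$. So the term $\gamma=1$ dominates
as $t\to\infty$, and the value is not zero.
\end{proof}

\begin{theo}\label{5.5}
Let $J$ be of finite type and $0\ne\varphi\in\cA_J$. The following are equivalent.

(i) $J$ is maximal among the subsets of $I$ of finite type.

(ii) For every $g$ with $H(g)\in\cT^\circ$, the series $E(\lambda,\varphi,g)$ converges absolutely
and locally uniformly on all of $\fa^*_{J,\C}$.

(iii) For every $g$ with $H(g)\in\cT^\circ$, it extends to an entire function of $\lambda$.
\end{theo}

\begin{proof}
Assume (i). For $\gamma\in P_J\bs G$ put $X=H(\gamma g)_J$ and $r=r_J(\gamma g)$. By \ref{2.5}.d,
$\tau_J(X)=1$. By \ref{3.3} for $K=J$, the term $\gamma$ is at most $C\exp(Cd(X)+Cr-e^{cr})$ when
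$\lambda$ is bounded. By \ref{2.5}.b and \ref{2.5}.c, the series is dominated by
$\sum_n\exp(L(n)-e^{cn})$, with $L$ as in the proof of \ref{5.3}. This gives (ii). Clearly (ii)
implies (iii), and (iii) implies (i) by \ref{5.4}.
\end{proof}

\begin{theo}\label{5.6}
Suppose $\cA_J\ne0$, and let $\Omega'\supsetneq\Omega_J$ be open and convex in $\fa_J^*$. There are
$\varphi\in\cA_J$ and $g$, with $H(g)\in\cT^\circ$, such that $E(\lambda,\varphi,g)$ has no
meromorphic extension to $\Omega'+i\fa_J^*$. In particular, all these series are meromorphic on
$\fa^*_{J,\C}$ if and only if the normalizer of $W_J$ in $W$ is finite.
\end{theo}

\begin{proof}
The set $\Omega'$ contains a boundary point $\sigma$ of $\Omega_J$. So there are distinct
$\beta_n\in\Sigma_J$ with $\sigma(\beta_n^\vee)/\rho(\beta_n^\vee)\to0$. By \ref{1.1}.4, after
passing to a subsequence, we can write $\beta_n=w_n^{-1}\beta$ with $w_n\in W(J)$. Here $J'=w_nJ$ is
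fixed, $J'\cup\{i\}$ is of finite type, and $\beta$ is a fixed positive root of $M_{J'\cup\{i\}}$
involving $\alpha_i$. Then $\lambda(\beta_n^\vee)=k\,(w_n\lambda)(\alpha_i^\vee)$ for a fixed integer
$k\ge1$. Let $s_0$ and $g$ be given by \ref{5.4} for $J'$, $i$ and a nonzero element of $\cA_{J'}$.
Let $\mathcal H_n$ be the hyperplane $\lambda(\beta_n^\vee)=ks_0$.

The operator $M(w_n,\lambda)$ is holomorphic and invertible outside a locally finite family of
hyperplanes $\lambda(\alpha^\vee)=s$, $\alpha\in\Phi_{w_n}$. None of these is parallel to
$\mathcal H_n$: the coroots $\alpha^\vee$ and $\beta_n^\vee$ have the same sign at $\sigma_J$ and
opposite signs at $w_n^{-1}\sigma_{J'}$. By the functional equation, the linear form
$E(\lambda,\cdot,g)$ on $\cA_J$ has a pole along every $\mathcal H_n$. So some element $\varphi$ of
a basis has a pole along $\mathcal H_n$ for infinitely many $n$.

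By \ref{4.1}.1, $\sigma_J(\beta_n^\vee)\ge c\,\rho(\beta_n^\vee)\to\infty$. As $s_0\neq0$,
infinitely many of these hyperplanes are distinct, and they contain points $\sigma+z_n\sigma_J$
with $z_n\to0$. Each of them has a connected trace on $\Omega'+i\fa_J^*$. A meromorphic extension to
this tube would thus have infinitely many polar hyperplanes meeting every neighbourhood of
$\sigma$, which is impossible. The last assertion follows from \ref{5.3}, \ref{4.1}.1 and
\ref{1.1}.4.
\end{proof}

\section{Appendix: examples and comparison}\label{s6}

\subsection{Examples}\label{6.1}

1) If $I$ is not of finite type and $J=I\sm\{i\}$ is, the series are entire. This covers all
maximal parabolic subgroups of the affine groups, the types $A_9$ and $D_9$ in $E_{10}$, and the
types $A_{10}$ and $D_{10}$ in $E_{11}$.

\medskip
2) The parabolic subgroup need not be maximal. If no pair of simple roots is of finite type, a
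Maass cusp form on any $M_{\{j\}}$ gives a function which is entire in all the variables.

\medskip
3) Take the Feingold-Frenkel matrix, for which $s_1s_2$, $s_2s_3$, $s_1s_3$ have orders $\infty$,
$3$, $2$. For $J=\{1\}$ we have $W(J)=\{1,s_3\}$. The series are meromorphic on $\C^2$ and are not
entire.

\medskip
4) At the other extreme, $\Omega_\emptyset$ is the open Tits cone of $\fa^*$. For a loop group it
is a half-space.

\subsection{Comparison with \cite{GMP} and \cite{CLL2}}\label{6.2}

1) Let $F=\Q$ and let $g$ be trivial at the finite places. Let $\Gamma$ be generated by the groups
$M_{\{i\}}(\Z)$. The argument of \ref{1.3} gives $G(\Q)=B(\Q)\Gamma$, and $\Gamma$ lies in every
$\bK_p$. So our series is a sum over $(\Gamma\cap P_J)\bs\Gamma$ of functions on the real group. One
recovers the series of \cite{CLL2} and, up to a shift of the parameter, that of \cite{GMP}.

\medskip
2) Property RD of \cite{CLL2} amounts to asking that $\rho_J(\alpha^\vee)<0$ whenever $\alpha>0$,
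$w^{-1}\alpha<0$ and $w$ is minimal in $W_Jw$; here $\rho_J$ is the half sum of the positive roots
of $M_J$. Realize $E_{10}$ on $\R^{10}$, with simple roots $x_{k+1}-x_k$ (forming $J$) and
$x_1+x_2+x_3$. The open Tits cone is given by $\sum x_k>(\sum x_k^2)^{1/2}$. The positive root
$\alpha=x_1+x_9+x_{10}$ is negative at $(-5/2,1,\dots,1)$, which lies in this cone and is dominant
for $J$. But $\rho_J(\alpha^\vee)=7/2$. So RD fails in this case.

\medskip
3) Like these authors, we have treated only unramified cusp forms, and only those $g$ which have a
translate under $G(F)$ with Iwasawa component in $\cT^\circ$. We have also assumed invariance under
$Z_J(F_\infty)$, which is no restriction for $F=\Q$. Nothing is claimed about the ``negative''
Eisenstein series of \cite{BK}.

\begin{thebibliography}{CGLLM}

\bibitem[Ar78]{Ar78} J.~Arthur, A trace formula for reductive groups I, \emph{Duke Math. J.} 45
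(1978), 911--952.

\bibitem[Ar80]{Ar80} J.~Arthur, A trace formula for reductive groups II, \emph{Compositio Math.} 40
(1980), 87--121.

\bibitem[BL]{BL} J.~Bernstein and E.~Lapid, On the meromorphic continuation of Eisenstein series,
arXiv:1911.02342.

\bibitem[BK]{BK} A.~Braverman and D.~Kazhdan, Representations of affine Kac-Moody groups over local
and global fields: a survey of some recent results, in \emph{European Congress of Mathematics},
Eur. Math. Soc. (2013), 91--117.

\bibitem[BH]{BH} B.~Brink and R.~Howlett, Normalizers of parabolic subgroups in Coxeter groups,
\emph{Invent. Math.} 136 (1999), 323--351.

\bibitem[CGLLM]{CGLLM} L.~Carbone, H.~Garland, K.-H.~Lee, D.~Liu and S.~D.~Miller, On the
convergence of Kac-Moody Eisenstein series, arXiv:2005.13636.

\bibitem[CLL1]{CLL1} L.~Carbone, K.-H.~Lee and D.~Liu, Eisenstein series on rank 2 hyperbolic
Kac-Moody groups, arXiv:1306.3280.

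\bibitem[CLL2]{CLL2} L.~Carbone, K.-H.~Lee and D.~Liu, Entirety of certain cuspidal Eisenstein
series on Kac-Moody groups, \emph{Algebra Number Theory} 16 (2022); arXiv:2008.11559.

\bibitem[De]{De} V.~Deodhar, On the root system of a Coxeter group, \emph{Comm. Algebra} 10 (1982),
611--630.

\bibitem[G06]{G06} H.~Garland, Absolute convergence of Eisenstein series on loop groups,
\emph{Duke Math. J.} 135 (2006), 203--260.

\bibitem[GMS]{GMS} H.~Garland, Eisenstein series on loop groups: Maass-Selberg relations 1--4;
part 3 in \emph{Amer. J. Math.} 129 (2007), 1277--1353.

\bibitem[GMP]{GMP} H.~Garland, S.~D.~Miller and M.~Patnaik, Entirety of cuspidal Eisenstein series
on loop groups, \emph{Amer. J. Math.} 139 (2017); arXiv:1304.4913.

\bibitem[Ka]{Ka} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge Univ.
Press (1990).

\bibitem[KO]{KO} B.~Kr\"otz and E.~Opdam, Analysis on the crown domain, \emph{Geom. Funct. Anal.}
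18 (2008), 1326--1421.

\bibitem[La71]{La71} R.~P.~Langlands, \emph{Euler products}, Yale Univ. Press (1971).

\bibitem[La76]{La76} R.~P.~Langlands, \emph{On the functional equations satisfied by Eisenstein
series}, Lecture Notes in Math. 544, Springer (1976).

\bibitem[LLO]{LLO} K.-H.~Lee, D.~Liu and T.~Oliver, Convergence of Kac-Moody Eisenstein series over
a function field, arXiv:2203.08628.

\bibitem[Li]{Li} D.~Liu, Eisenstein series on loop groups, \emph{Trans. Amer. Math. Soc.} 367
(2015), 2079--2135.

\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein
series}, Cambridge Tracts in Math. 113 (1995).

\bibitem[MN]{MN} C.~B.~Morrey and L.~Nirenberg, On the analyticity of the solutions of linear
elliptic systems of partial differential equations, \emph{Comm. Pure Appl. Math.} 10 (1957),
271--290.

\bibitem[Ro]{Ro} G.~Rousseau, Groupes de Kac-Moody d\'eploy\'es sur un corps local, II. Masures
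ordonn\'ees, \emph{Bull. Soc. Math. France} 144 (2016), 613--692. The numbering is that of the
version of February 2012.

\end{thebibliography}

\end{document}
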